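\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,enumitem,hyperref}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{lemma}[Theorem]{Lemma}
\newtheorem{proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Alt}{Alt}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ball}{\mathsf{B}}
\newcommand{\Orb}{\mathcal{O}}
\newcommand{\Com}{\mathcal{C}}

\begin{document}
\title{Isomorphisms between automorphism groups of full shifts\\ over residually finite groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $G$ be an infinite, finitely generated, residually finite group and let $A$ be a finite alphabet. We prove that the abstract group $\Aut(A^G)$ of reversible cellular automata determines $|A|$, even when $G$ is allowed to vary. Among free groups, and among orientable surface groups, it determines $G$ as well. This solves the isomorphism problem for automorphism groups of full shifts over these groups. The main step recovers the actions of $\Aut(A^G)$ on periodic orbits from its finite quotients.
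\end{abstract}

\section{Introduction}

Our main result is the following.

\begin{Theorem}\label{thm:alphabet}
Let $G$ and $H$ be finitely generated groups, with $G$ infinite and residually finite, and let $A$ and $B$ be finite sets with at least two elements. If $\Aut(A^G)\cong\Aut(B^H)$, then $|A|=|B|$, and $H$ is infinite and residually finite.
\end{Theorem}

Here $A^G$ is the \emph{full shift} over $G$, and $\Aut(A^G)$ is the group of homeomorphisms of $A^G$ which commute with translation by $G$. The isomorphism is one of abstract groups.

The proof also compares the subgroup growth of $G$ with that of $H$. In several families this gives a complete classification.

\begin{Theorem}\label{thm:families}
Suppose that $G$ and $H$ lie in the same one of the following classes:
\begin{enumerate}
\item non-trivial free groups of finite rank,
\item fundamental groups of closed orientable surfaces of genus at least two,
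\item non-trivial free abelian groups of finite rank.
\end{enumerate}
For $A$ and $B$ as above, $\Aut(A^G)\cong\Aut(B^H)$ if and only if $G\cong H$ and $|A|=|B|$.
\end{Theorem}

The study of $\Aut(A^{\Z})$ goes back to Hedlund \cite{Hedlund}. Ryan \cite{Ryan} showed that its centre is generated by the shift, and one can tell two symbols from four by asking whether this generator is a square. Boyle, Lind and Rudolph \cite{BLR} asked whether the groups for two and three symbols are isomorphic. Each embeds in the other by a theorem of Kim and Roush \cite{KimRoush}. Hochman \cite{Hochman} studied the groups over $\Z^d$, where the dimension is a further unknown. The closest earlier results known to us concern the larger \emph{stabilized} automorphism groups over $\Z$, introduced by Hartman, Kra and Schmieding \cite{HKS}. Schmieding \cite{Schmieding} proved that these determine $\log|A|$ up to a rational factor.

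Barbieri, Carrasco-Vargas and Rivera-Burgos \cite{BCR} extended Ryan's theorem and the method of markers to arbitrary infinite groups. Over a non-abelian free group the centre of $\Aut(A^G)$ is trivial, so it gives no information about the alphabet. Our argument makes no use of a central shift, and treats $\Z$ in the same way as any other group.

For a subgroup $L\le G$ of large finite index, we construct a set $\Orb_L$ consisting of almost all the $G$-orbits whose point stabilisers are conjugate to $L$. The group $\Aut(A^G)$ induces the full symmetric group on $\Orb_L$. The next theorem allows us to recognise these actions algebraically.

\begin{Theorem}\label{thm:quotients}
Let $G$ be infinite and finitely generated, and let $2\le|A|<\infty$. There is a finite non-abelian simple subgroup $D\le\Aut(A^G)$ such that every normal subgroup of finite index which does not contain $D$ acts trivially on some $\Orb_L$.
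\end{Theorem}

Here is an outline of the proof. We use automorphisms which permute a few symbols wherever a marker occurs, in the tradition of \cite{Hedlund,BLR}; our word \emph{gate} is borrowed from Salo \cite{Salo}. In a finite quotient, the image of a gate depends only on what it does near finitely many periodic patterns. We may therefore shrink its support without changing its image. Commutators of two kinds of gate can then be made to fix any subshift which avoids a certain finite set. If the kernel could move this set off itself, the two kinds of gate would commute in the quotient, and $D$ would be killed. This last step adapts the displacement argument of Higman \cite{Higman} and Epstein \cite{Epstein}.

It follows that an isomorphism matches sets $\Orb_L$ for $G$ with the corresponding sets for $H$. We deduce Theorems~\ref{thm:alphabet} and~\ref{thm:families} by comparing their sizes. For this we use a lower bound for linear forms in logarithms and, for general $G$, the classification of finite simple groups. We do not prove that $G\cong H$ in the generality of Theorem~\ref{thm:alphabet}.

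Section~\ref{sec:periodic} constructs the sets $\Orb_L$. Section~\ref{sec:quotients} proves Theorem~\ref{thm:quotients}, and Section~\ref{sec:iso} proves the other two theorems.

\section{Actions on periodic orbits}\label{sec:periodic}

In this section and the next, $G$ is an infinite finitely generated group, $A$ is a finite set containing distinct symbols $0$ and $1$, and $\Gamma=\Aut(A^G)$. We first build transpositions of periodic orbits, and then show that they connect almost all orbits of a given type. For $G=\Z$, the action on periodic orbits is studied in \cite{BK,BLR}.

\subsection{Notation and definitions}

Give $G$ a left-invariant word metric. Write $\Ball(g,r)$ for the closed ball about $g$, and put $\Ball_r=\Ball(1,r)$. Elements of $G$ are called \emph{sites} and elements of $A^G$ \emph{configurations}. The action is $(gx)(h)=x(g^{-1}h)$. A \emph{subshift} is a closed $G$-invariant set. By compactness, each $\gamma\in\Gamma$ has a \emph{radius}: a number $t$ such that $(\gamma x)(g)$ depends only on the restriction of $g^{-1}x$ to $\Ball_t$. We write $[a,b]=a^{-1}b^{-1}ab$.

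Let $L\le G$ have finite index $n$, and let $\Delta=L\backslash G$ be its Schreier graph, on which $G$ acts from the right. The group $W=N_G(L)/L$ acts freely on $\Delta$ from the left, and consists of all permutations of $\Delta$ which commute with $G$. Its order $w(L)$ divides $n$.

\begin{Definition}
A \emph{colouring} of $\Delta$ is a configuration fixed by $L$, regarded as a map $\Delta\to A$. It is \emph{exact} if its stabiliser is $L$. The \emph{distance} between two colourings is the number of vertices where they differ, and colourings at distance one are \emph{adjacent}. A \emph{system} is a minimal $G$-invariant partition of $\Delta$ whose blocks are not singletons.
\end{Definition}

A $G$-orbit with stabilisers conjugate to $L$ contains precisely $w(L)$ exact colourings, and these form a $W$-orbit. A colouring fails to be exact if and only if it is constant on the blocks of some system. The blocks of distinct systems through a given vertex meet only in that vertex. Hence there are at most $n-1$ systems, and at most $n/2$ of them have blocks of size at least three.

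Suppose that $j$ vertices are coloured uniformly and independently, and that the other colours are prescribed. A block containing $t$ of the random vertices is monochromatic with probability at most $|A|^{-t/2}$. Therefore
\begin{equation}\label{eq:prob}
\Pr(\text{the colouring is not exact})\le (n-1)|A|^{-j/2}.
\end{equation}

\begin{Definition}
A subgroup of finite index is \emph{$r$-deep} if one of its conjugates meets $\Ball_r$ only in the identity.
\end{Definition}

The index of an $r$-deep subgroup is at least $|\Ball_{\lfloor r/2\rfloor}|$. A residually finite group has $r$-deep normal subgroups for every $r$.

\subsection{Proofs}

\begin{lemma}\label{lem:swap}
Let $x,x'$ be adjacent exact colourings of $\Delta$. There is an involution in $\Gamma$ which exchanges $x$ and $x'$, and fixes every configuration outside $Gx\cup Gx'$ whose orbit has at most $n$ points.
\end{lemma}
\begin{proof}
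Let $v$ be the vertex where $x$ and $x'$ differ, and put $P(u)=\{x(u),x'(u)\}$ for $u\in\Delta$. Say that a configuration $y$ has \emph{phase $u$ at $g$ to radius $r$} if $y(gh)\in P(uh)$ for all $h\in\Ball_r$.

We claim that for $u\ne u'$ there is $h\in G$ with $P(uh)\cap P(u'h)=\emptyset$. Suppose not, and consider the graph on $\Delta$ with edges $\{uh,u'h\}$, $h\in G$. Its components form a $G$-invariant partition without singletons. Each component is finite and vertex-transitive, so has no cut vertex. The colouring $x$ is constant along edges which avoid $v$. It is therefore constant on each component which avoids $v$. It is also constant on the component of $v$ with $v$ removed, and its value there lies in $P(v)$. Thus $x$ or $x'$ is constant on every component, contrary to exactness.

So there is $s$ such that phases to radius $s$ are unique. Take $r\ge 2s+2$, and call $g$ \emph{active} in $y$ if $y$ has phase $v$ at $g$ to radius $r$. Let $\tau$ exchange the two symbols of $P(v)$ at every active site.

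If $g$ and $gh$ are active in one configuration and $h\in\Ball_r$, then comparing phases at a midpoint of a geodesic between them gives $vh=v$. Exchanging the symbol at $gh$ thus respects the condition for $g$ to be active. Hence every site active in $y$ is active in $\tau y$. Applying the same observation in $\tau y$ shows that every site active in $\tau y$ is active in $y$. So $\tau$ is an involution in $\Gamma$, and uniqueness of phases gives $\tau x=x'$.

Only finitely many configurations $y$ have orbits of size at most $n$. If $r$ is large and such a $y$ has an active site, then after translation $y(h)\in P(Lh)$ for all $h\in G$. If $k$ fixes $y$, then $y$ has both phases $L$ and $Lk$ at $1$, so $k\in L$. The stabiliser of $y$ is therefore $L$, and $y\in\{x,x'\}$.
\end{proof}

We shall use the following observation twice. If a set contains a proportion at least $1-\varepsilon$ of all colourings, then it has a subset, connected under adjacency, of proportion at least $1-(n+1)\varepsilon$. To see this, pass between two independent random colourings one vertex at a time. Each of the $n+1$ stages is uniformly distributed.

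\begin{lemma}\label{lem:giant}
There is $n_0$ such that, for $n\ge n_0$, the adjacency graph of exact colourings has a component $\Com_L$ containing a proportion at least $1-n^2|A|^{-n/2}>9/10$ of all colourings. Every exact colouring with at most $3n/4$ non-exact neighbours lies in $\Com_L$.
\end{lemma}
\begin{proof}
The first assertion follows from \eqref{eq:prob} and the observation.

Let $x$ be as in the second assertion. Recolour the vertices one at a time, in a random order and with independent uniform colours. Put $\ell=\lceil 6\log_2n\rceil$. By \eqref{eq:prob}, the probability that some stage $j\ge\ell$ is not exact is at most $1/n$.

The earlier stages are at distance less than $\ell$ from $x$. The path visits at most one colouring at each distance $i$ from $x$. By symmetry, it visits any given one with probability at most $\binom ni^{-1}\le(i/n)^i$. In particular it visits a non-exact neighbour of $x$ with probability at most $3/4$.

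Fix a system, and count the colourings at distance $i$ from $x$ which are constant on its blocks. Every block on which $x$ is not constant must be altered, and there is at least one such block. Every other block is altered at all of its vertices or at none, so at most $\lfloor(i-1)/2\rfloor$ of these are altered. The count is thus at most $|A|^in^{\lfloor(i-1)/2\rfloor}$. For $i\ge2$ we have $1+\lfloor(i-1)/2\rfloor-i\le -i/3$. Summing over systems, the probability of visiting a non-exact colouring at a distance $2\le i<\ell$ is at most
\[
\sum_{2\le i<\ell}\bigl(\ell|A|n^{-1/3}\bigr)^i=o(1).
\]
The last stage is uniformly distributed, so the component of $x$ has proportion at least $1/4-o(1)$. For large $n$ it must be $\Com_L$.
\end{proof}

We take $n_0$ large enough that $|A|^n/(2n)>6$ for $n\ge n_0$.

\begin{proposition}\label{prop:orbits}
To each conjugacy class of subgroups $L$ of finite index $n\ge n_0$ one can attach a $\Gamma$-invariant set $\Orb_L$ of $G$-orbits with stabilisers conjugate to $L$, such that:
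\begin{enumerate}
\item $Gx\in\Orb_L$ for all $x\in\Com_L$, and
\[
\bigl(1-n^2|A|^{-n/2}\bigr)\frac{|A|^n}{w(L)}\le|\Orb_L|\le\frac{|A|^n}{w(L)};
\]
\item if $L_1,\dots,L_k$ are pairwise non-conjugate, then $\Gamma\to\prod_j\Sym(\Orb_{L_j})$ is surjective.
\end{enumerate}
\end{proposition}
\begin{proof}
The group $\Gamma$ permutes the $G$-orbits with stabilisers conjugate to $L$, of which there are at most $|A|^n/w(L)$. Call two of them equivalent if they are equal, or if their transposition is induced by an element of $\Gamma$. This is a $\Gamma$-invariant equivalence relation. By Lemma~\ref{lem:swap}, all the orbits which meet $\Com_L$ lie in one class $\Orb_L$. This class contains more than half of the orbits, so it is invariant. This proves (1).

For (2), order the $L_j$ by increasing index. The kernel of the action on $\Orb_{L_1}\cup\dots\cup\Orb_{L_{j-1}}$ is normal in $\Gamma$, and by Lemma~\ref{lem:swap} it induces a transposition of $\Orb_{L_j}$. Since $\Gamma$ induces all of $\Sym(\Orb_{L_j})$, so does this kernel. Induction on $j$ finishes the proof.
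\end{proof}

\begin{lemma}\label{lem:deep}
If $\gamma\in\Gamma$ is not central, then there is $r$ such that $\gamma$ acts non-trivially on $\Orb_L$ for every $r$-deep subgroup $L$.
\end{lemma}
\begin{proof}
Choose $\gamma'$ not commuting with $\gamma$. Some pattern on a ball $\Ball_t$ forces $(\gamma\gamma'x)(1)\ne(\gamma'\gamma x)(1)$. If $L$ is $2t$-deep, then $h\mapsto uh$ is injective on $\Ball_t$ for some $u\in\Delta$. So $\gamma\gamma'x\ne\gamma'\gamma x$ for a proportion at least $|A|^{-|\Ball_t|}$ of the colourings.

There is $c$, independent of $L$, such that $\gamma$ takes adjacent colourings to colourings at distance at most $c$. Call $x\in\Com_L$ \emph{generic} if its distance from $\omega x$ exceeds $c+1$ for all $\omega\in W\setminus\{1\}$. Each such $\omega$ has at most $n/2$ cycles on $\Delta$. A colouring $x$ is determined by one colour on each cycle, together with the vertices where $x$ and $\omega x$ differ and its colours there. Hence the proportion of non-generic colourings is at most $n^{O(1)}|A|^{-n/2}$.

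Suppose that $\gamma$ is trivial on $\Orb_L$. For generic $x$ we then have $\gamma x=\omega_xx$ with $\omega_x\in W$. If $x,x'$ are generic and adjacent, then $\omega_xx$ and $\omega_{x'}x$ are at distance at most $c+1$, so $\omega_x=\omega_{x'}$. By the observation before Lemma~\ref{lem:giant}, $\gamma$ agrees with a single $\omega\in W$ on a proportion $1-o(1)$ of the colourings. As $\gamma'$ permutes the colourings and commutes with $\omega$, we get $\gamma\gamma'x=\gamma'\gamma x$ for a proportion $1-o(1)$. This is impossible when $L$ is deep enough.
\end{proof}

\section{Finite quotients of \texorpdfstring{$\Aut(A^G)$}{Aut}}\label{sec:quotients}

We now construct the group $D$ and prove Theorem~\ref{thm:quotients}. We need markers which enclose two independent registers.

\subsection{Frames and gates}

Choose a set $E=E_1\sqcup E_2$ of six pairwise non-adjacent sites, with $|E_1|=|E_2|=3$. Choose $\rho\ge2$ with $E\subseteq\Ball_{\rho-1}$, and a site $k_0$ of length $10\rho$. Put
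\[
K=(\Ball_\rho\setminus E)\cup\{k_0\},\qquad R=100\rho .
\]

\begin{Definition}
A site $m$ is a \emph{frame} of $x$ if $x$ equals $1$ on $mK$ and $0$ on $m(\Ball_R\setminus(K\cup E))$. The sites of $mE$ are its \emph{holes}, and those of $mE_i$ its \emph{$i$-holes}.
\end{Definition}

\begin{lemma}\label{lem:frames}
If $m\ne m'$ are frames of $x$, then $mE\cap\Ball(m',R)=\emptyset$. In particular, their distance exceeds $99\rho$. Rewriting any set of holes of $x$ leaves the set of frames unchanged.
\end{lemma}
\begin{proof}
Suppose that a hole of $m$ lies in $\Ball(m',R)$. If $m$ and $m'$ are more than $20\rho$ apart, take one step from this hole towards $m'$. The new site lies in $mK$, and its distance from $m'$ is between $19\rho$ and $R$. It must carry both $1$ and $0$, which is absurd.

Otherwise $g=m'^{-1}m$ satisfies $gK\subseteq\Ball_R$, and so $gK\subseteq\Ball_\rho\cup\{k_0\}$. The set $\Ball_\rho\setminus E$ has at least two points, so $g$ takes one of them into $\Ball_\rho$. Hence $g\in\Ball_{2\rho}$ and $gk_0\notin\Ball_\rho$. This forces $gk_0=k_0$, and $m=m'$.

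Now let $x'$ arise from $x$ by rewriting holes. By the first assertion, every frame of $x$ is a frame of $x'$. A new frame would lie within distance $R$ of a hole of an old one, contradicting the first assertion for $x'$.
\end{proof}

Fix $n_1\ge\max\{n_0,|\Ball_{80R}|\}$ such that $6n^2<|A|^{n/2}$ for $n\ge n_1$. Fix also a site $k_1$ of length $n_1+200R$.

\begin{Definition}
A frame $m$ is \emph{rich} if every site of $\Ball(m,100R)$ is within distance $5R$ of a frame, and $\Ball(mk_1,n_1)$ contains no frame.
\end{Definition}

Richness is a local condition, unaffected by rewriting holes. Rich frames exist: place frames at a maximal $3R$-separated subset of $\Ball_{100R}$ containing $1$, and write $0$ elsewhere.

\begin{lemma}\label{lem:rich}
Suppose that $x$ has a rich frame and that its stabiliser $L$ has finite index $n$. Then $n>n_1$, the frames occupy at most $n/98$ vertices of $L\backslash G$, and $Gx\in\Orb_L$.
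\end{lemma}
\begin{proof}
Every site is within distance $n-1$ of a frame, so $n>n_1$. The balls of radius $49\rho$ about the frame vertices are disjoint, and each has at least $98$ vertices. This gives the second assertion.

We bound the number of non-exact neighbours of $x$. A system with blocks of size at least three accounts for at most one of them. A system with blocks of size two accounts for at most two. If it accounts for any, then $x$ is constant on all of its blocks but one. Let $\iota\in W$ be the involution whose cycles are the blocks of such a system.

Since $n>|\Ball_{80R}|$, there are vertices at distances $0$, $40R$ and $80R$ from the rich frame. Near them we find three frame vertices whose $R$-balls are disjoint. One of these balls avoids the exceptional block, so $\iota$ takes its centre to a frame vertex. As $W$ acts freely, there are at most $3n/98$ possibilities for $\iota$. Thus $x$ has at most $n/2+6n/98<3n/4$ non-exact neighbours, and Lemma~\ref{lem:giant} applies.
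\end{proof}

Identify both $A^{E_1}$ and $A^{E_2}$ with $Q=A^3$. Let $D\le\Gamma$ be the copy of $\Alt(Q\times Q)$ which acts simultaneously on the holes of all rich frames.

For $i=1,2$, let $x^{(i)}$ be obtained from $x$ by writing a new symbol $*$ in every $i$-hole. The map $x\mapsto x^{(i)}$ is equivariant, and its value at $g$ depends only on $x$ restricted to $\Ball(g,2R)$. By Lemma~\ref{lem:frames}, its fibre through $x$ consists of all rewritings of the $i$-holes of $x$. So we may speak of the frames of $x^{(i)}$. Put
\[
\Omega_i=\{x^{(i)} \mid 1\text{ is a frame of }x\}.
\]

\begin{Definition}
Let $f:\Omega_i\to\Alt(Q)$ be continuous. The \emph{$i$-gate} of $f$ applies $f(m^{-1}x^{(i)})$ to the word on $mE_i$, at every frame $m$ of $x$. If $f$ equals $\lambda$ on a clopen set $U$ and is trivial elsewhere, we write $\lambda_U$ for the gate, and call a frame $m$ \emph{active} when $m^{-1}x^{(i)}\in U$.
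\end{Definition}

An $i$-gate does not change $x^{(i)}$. We thus have a homomorphism $C(\Omega_i,\Alt(Q))\to\Gamma$.

\subsection{The support of a finite quotient}

For the rest of this section, $\pi$ is a homomorphism from $\Gamma$ to a finite group.

Let $Z_i\subseteq\Omega_i$ be the set of points at which every $f$ with gate in $\ker\pi$ is trivial. Near a point outside $Z_i$, some such $f$ is a non-trivial constant. Taking commutators, and using the simplicity of $\Alt(Q)$, shows that $\lambda_U\in\ker\pi$ for every $\lambda$ and every clopen $U$ in that neighbourhood. By compactness, the gate of $f$ lies in $\ker\pi$ if and only if $f$ is trivial on $Z_i$.

Consequently $Z_i$ is finite, and the image of the $i$-gates under $\pi$ is a direct product $\prod_{z\in Z_i}S_z$ of copies of $\Alt(Q)$. The gate of $f$ has coordinate $f(z)$ in $S_z$.

\begin{lemma}\label{lem:periodic}
If $z\in Z_i$ and $1$ is a rich frame of $z$, then $Gz$ is finite.
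\end{lemma}
\begin{proof}
We first show that $m^{-1}z\in Z_i$ for each frame $m$ of $z$. We may assume $m^{-1}z\ne z$. Choose a clopen neighbourhood $U$ of $z$ with $m^{-1}U\subseteq\Omega_i\setminus U$. Exchanging the words on $gE_i$ and $gmE_i$ whenever $g^{-1}x^{(i)}\in U$ defines an involution in $\Gamma$. It conjugates $\lambda_V$ to $\lambda_{m^{-1}V}$ for every clopen $V\subseteq U$, and the claim follows.

Let $L$ be the stabiliser of $z$. Since $Z_i$ is finite, the frames of $z$ occupy finitely many vertices of $\Delta=L\backslash G$. Suppose that $\Delta$ is infinite. We shall use its frame-free part to enlarge the register.

Choose $r$ such that distinct members of $Z_i$ differ on $\Ball_r$. Call $m$ an \emph{anchor} of $x$ if it is a rich frame and $m^{-1}x^{(i)}$ agrees with $z$ on $\Ball_r$. For some $t\ge R$, this depends only on $x$ restricted to $\Ball(m,t)$. Choose $k$ with $|\Alt(Q\times A^k)|>|\pi(\Gamma)|$. Choose $g_1,\dots,g_k\in G$ so that the vertices $Lg_j$ are at distance more than $3t+200R$ from each other and from the frame vertices of $z$.

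Let $T(x)$ be the set of sites $mg_j$ with $m$ an anchor of $x$. Call an anchor $m$ \emph{good} if, for every $j$:
\begin{enumerate}[label=(\alph*)]
\item $mg_j\ne m'g_{j'}$ whenever $m'$ is an anchor and $j'\ne j$;
\item $x$ has no anchor in $\Ball(mg_j,3t)$;
\item no configuration which agrees with $x$ off $T(x)$ has an anchor in $\Ball(mg_j,t)$.
\end{enumerate}
These conditions are local. The sets $mE_i\cup\{mg_1,\dots,mg_k\}$, for good anchors $m$, are pairwise disjoint. We claim that rewriting them changes neither the anchors nor the good anchors.

Consider a site $p$. If $\Ball(p,t)$ contains no site $mg_j$ with $m$ good, then only $i$-holes are rewritten in it, and this does not affect whether $p$ is an anchor. If it does contain such a site, then by (b) only sites of $T(x)$ are rewritten in it, and by (c) the site $p$ is an anchor neither before nor after. So the anchors are unchanged, and with them $T(x)$ and conditions (a) and (b). Given $T(x)$, condition (c) depends only on $x$ restricted to $\Ball(mg_j,2t)\setminus T(x)$, which is untouched when (b) holds. This proves the claim.

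Thus $\Alt(Q\times A^k)$ acts by automorphisms, simultaneously at all good anchors. By the choice of $k$, its image lies in $\ker\pi$. In particular, for $\mu\in\Alt(Q)$, the automorphism $\kappa_\mu$ which applies $\mu$ to the $i$-holes of every good anchor lies in $\ker\pi$.

Now suppose that $x^{(i)}=z$. The set of anchors is $L$, and the anchor $1$ satisfies (a) and (b). To verify (c), suppose that $y$ agrees with $x$ off $T(x)$ and has an anchor $p\in\Ball(g_j,t)$. Since $\Delta$ is infinite, it has a vertex at distance $100R$ from $Lp$. Hence there is $h\in\Ball(p,100R)$ such that $Lh$ is at distance at least $50R$ from $Lg_j$. By richness, $y$ has a frame within $5R$ of $h$. The $R$-ball about this frame misses $T(x)=Lg_1\cup\dots\cup Lg_k$, so it is a frame of $x$. It lies within $t+105R$ of $g_j$, a contradiction.

So $1$ is a good anchor whenever $x^{(i)}=z$. By locality, this remains true whenever $x^{(i)}$ lies in a small clopen neighbourhood $U$ of $z$. Then $[\kappa_\mu,\lambda_U]=[\mu,\lambda]_U$ lies in $\ker\pi$ for all $\lambda,\mu$. This contradicts $z\in Z_i$.
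\end{proof}

\subsection{Shrinking supports}

Let $z\in Z_i$ have finite orbit, and put $\Sigma_z=\{x\mid x^{(i)}\in Gz\}$. Choose $s$ such that distinct members of $Gz\cup Z_i$ differ on $\Ball_s$.

\begin{Definition}
A site $g$ is \emph{regular} in $x$ if $g^{-1}x^{(i)}$ agrees on $\Ball_{s+1}$ with a member of $Gz$. The \emph{$z$-depth} of $g$ is its distance from the set of sites which are not regular. For $\lambda\in\Alt(Q)$ and $r\ge0$, the gate $\lambda_{z,r}$ applies $\lambda$ at the frames $m$ of $z$-depth at least $r$ for which $m^{-1}x^{(i)}$ agrees with $z$ on $\Ball_s$.
\end{Definition}

Adjacent regular sites determine the same translate of $z$. So if $g$ has depth at least $r\ge1$, then $x^{(i)}$ agrees with a member of $Gz$ on $\Ball(g,r)$, and $x$ agrees there with a point of $\Sigma_z$. The element $\pi(\lambda_{z,r})$ is the copy $\lambda_z$ of $\lambda$ in $S_z$, whatever the value of $r$.

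\begin{lemma}\label{lem:central}
If $\gamma\in\Gamma$ fixes $\Sigma_z$ pointwise, then $\pi(\gamma)$ centralises $S_z$.
\end{lemma}
\begin{proof}
Choose $c$, exceeding $\rho$ plus the radius of $\gamma$, such that $\gamma^{\pm1}x$ agrees with $x$ on $\Ball(g,s+1+2R)$ whenever $g$ has depth at least $c$ in $x$. Such a site is regular in $\gamma^{\pm1}x$. It follows that the depths of any site in $x$ and in $\gamma x$ differ by at most $c$, or are both infinite.

Suppose that $x'$ arises from $x$ by rewriting $i$-holes at frames of depth at least $2c$. Then $\gamma x'$ arises from $\gamma x$ by the same rewriting. Indeed, $x$ and $x'$ have the same depths. A site within the radius of $\gamma$ from a rewritten hole has depth at least $c$, so $\gamma$ changes it in neither configuration. At all other sites $\gamma x'$ agrees with $\gamma x$.

Let $M(x)$ be the set of frames of $\gamma x$ active for $\lambda_{z,4c}$. It contains the frames of $x$ active for $\lambda_{z,5c}$, and is contained in those active for $\lambda_{z,3c}$. By the preceding paragraph, $M(x)$ is unaffected by rewriting $i$-holes at frames of depth at least $2c$, and $\gamma^{-1}\lambda_{z,4c}\gamma$ applies $\lambda$ at the frames in $M(x)$. Hence
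\[
\delta_\lambda=\gamma^{-1}\lambda_{z,4c}\,\gamma\,\lambda_{z,5c}^{-1}
\]
applies $\lambda$ at those frames in $M(x)$ which have depth less than $5c$. The map $\lambda\mapsto\delta_\lambda$ is a homomorphism.

The gate $\nu_\mu=\mu_{z,3c}\mu_{z,5c}^{-1}$ lies in $\ker\pi$, and applies $\mu$ at all of these frames. It acts only at depth at least $3c$, so $[\delta_\lambda,\nu_\mu]=\delta_{[\lambda,\mu]}$. Since $\Alt(Q)$ is perfect, every $\delta_\lambda$ lies in $\ker\pi$. This says that $\pi(\gamma)$ commutes with $\lambda_z$.
\end{proof}

Now let $z\in Z_1$ and $z'\in Z_2$ have finite orbits, and let $L_0$ be a normal subgroup of finite index in $G$ which fixes both. Let $\Phi$ be the set of configurations which are fixed by $L_0$ and arise from a point of $\Sigma_z$ by rewriting holes of either kind. This set is finite and $G$-invariant.

\begin{lemma}\label{lem:local}
Let $Y$ be a subshift disjoint from $\Phi$, and let $\lambda,\mu\in\Alt(Q)$. For some $r$, the commutator $[\lambda_{z,r},\mu_{z',r}]$ fixes $Y$ pointwise.
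\end{lemma}
\begin{proof}
Suppose not. Let $r$ be a large multiple of $60$, put $\alpha=\lambda_{z,r}$ and $\beta=\mu_{z',r}$, and choose $y\in Y$ with $\alpha\beta y\ne\beta\alpha y$. The two gates write in different holes. So one of them, applied to $y$, changes the set of frames active for the other. We treat the case where, for infinitely many $r$, some frame $m$ is active for $\alpha$ in exactly one of $y$ and $\beta y$. The other case is the same with the roles exchanged.

Let $y^*\in\{y,\beta y\}$ be the configuration in which $m$ is active. There must be a frame $m'$ active for $\beta$ at distance at most $r+O(1)$ from $m$, and it is active for $\beta$ in both $y$ and $\beta y$. Let $p$ be a midpoint of a geodesic from $m$ to $m'$. In $y^*$, both the $z$-depth and the $z'$-depth of $p$ are at least $r/3$.

If the $z'$-depth of $p$ is at least $21r/20$, put $p'=p$. Otherwise obtain $p'$ by moving $r/10$ steps towards a nearest site which is not regular for $z'$. In either case both depths of $p'$ are at least $r/5$. Moreover, on $\Ball(p',r/20)$ the $z'$-depth is everywhere at least $r$ or everywhere less than $r$. Therefore $y$ agrees on $\Ball(p',r/20-\rho)$ with $y^*$ or with $\mu_{z',0}^{-1}y^*$.

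Translate $p'$ to $1$, and let $r\to\infty$ along a subsequence for which the translates of $y^*$ and $y$ converge. The first limit is a point $u\in\Sigma_z\cap\Sigma_{z'}$. It is determined by $u^{(1)}$ and $u^{(2)}$, so it is fixed by $L_0$. The second limit lies in $Y$ and equals $u$ or $\mu_{z',0}^{-1}u$. Both of these points lie in $\Phi$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:quotients}]
Let $\pi$ be the quotient map by a normal subgroup of finite index which does not contain $D$. Then $\pi$ is injective on $D$. Choose $o\in Q$ and $\lambda\in\Alt(Q)$ moving $o$. Let $d_1\in D$ apply $\lambda$ to the first coordinate when the second is $o$, and define $d_2$ symmetrically. These elements do not commute, and $d_i$ is an $i$-gate acting only at rich frames. Hence there are $z\in Z_1$ and $z'\in Z_2$, each with a rich frame at $1$, such that
\begin{equation}\label{eq:noncomm}
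[S_z,S_{z'}]\ne1 .
\end{equation}
Their orbits are finite by Lemma~\ref{lem:periodic}. Define $L_0$ and $\Phi$ as above.

By Lemma~\ref{lem:rich}, the $G$-orbits in $\Phi$ lie in sets $\Orb_{L_1},\dots,\Orb_{L_k}$, with the $L_j$ pairwise non-conjugate of index greater than $n_1$. Let $L_j$ have index $n$. When all holes are erased, the points of $\Phi$ become translates of a single pattern. If $L_j$ fixes a point of $\Phi$, this pattern has at most $n$ translates, and the holes occupy at most $n/2$ vertices of $L_j\backslash G$. So $\Phi$ accounts for at most $n|A|^{n/2}<|\Orb_{L_j}|/3$ members of $\Orb_{L_j}$.

Suppose that $\ker\pi$ acts non-trivially on every $\Orb_{L_j}$. By Proposition~\ref{prop:orbits}(2), its image is a normal subgroup of $\prod_j\Sym(\Orb_{L_j})$ with non-trivial projections, and so contains $\prod_j\Alt(\Orb_{L_j})$. There is thus $\gamma\in\ker\pi$ with $\gamma\Phi\cap\Phi=\emptyset$. The points of $\Sigma_z$ fixed by $L_0$ lie in $\Phi$, and $\gamma$ preserves stabilisers. Therefore the subshift $Y=\gamma\Sigma_z$ is disjoint from $\Phi$.

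For any $\lambda,\mu\in\Alt(Q)$, Lemma~\ref{lem:local} gives an element $\kappa$ which fixes $Y$ pointwise and has $\pi(\kappa)=[\lambda_z,\mu_{z'}]$. Then $\gamma^{-1}\kappa\gamma$ fixes $\Sigma_z$ pointwise and has the same image under $\pi$. By Lemma~\ref{lem:central}, $[[S_z,S_{z'}],S_z]=1$. Since $S_z$ is perfect, the three subgroups lemma gives $[S_z,S_{z'}]=1$, contrary to \eqref{eq:noncomm}.
\end{proof}

\section{The isomorphism problem}\label{sec:iso}

Let $G,H,A,B$ be as in Theorem~\ref{thm:alphabet}, and fix an isomorphism $\varphi:\Aut(A^G)\to\Aut(B^H)$. By Proposition~\ref{prop:orbits} these groups are infinite, so $H$ is infinite and the preceding sections apply to $B^H$.

\subsection{Matching periodic orbits}

We use the following special case of the theorem of Baker and W\"ustholz \cite{BW}.

\begin{Theorem}[Baker and W\"ustholz]\label{thm:baker}
There is a constant $C$ with the following property. For $i=1,2,3$, let $\alpha_i$ be a positive rational with numerator and denominator at most $h_i$, and let $b_i$ be an integer with $|b_i|\le M$, where $h_i,M\ge3$. If $\Lambda=\sum_i b_i\log\alpha_i$ is not zero, then
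\[
\log|\Lambda|\ge -C\log h_1\log h_2\log h_3\log M .
\]
\end{Theorem}

\begin{proposition}\label{prop:match}
There is $r$ such that every $r$-deep subgroup $L\le G$ has a \emph{partner}: a subgroup $L'\le H$ of finite index with a $\varphi$-equivariant bijection $\Orb_L\to\Orb_{L'}$. Non-conjugate subgroups have non-conjugate partners. If $n$ and $n'$ are the indices of $L$ and $L'$, then $n/n'$ is bounded above and below by positive constants, and
\begin{equation}\label{eq:match}
|A|^n\,w(L')=|B|^{n'}\,w(L).
\end{equation}
Moreover $H$ is residually finite, so the same statements hold with $G$ and $H$ exchanged.
\end{proposition}
\begin{proof}
Let $D'\le\Aut(B^H)$ be given by Theorem~\ref{thm:quotients}. If $L$ is deep enough, then $\varphi^{-1}(D')$ acts non-trivially on $\Orb_L$ by Lemma~\ref{lem:deep}. So there is $L'$ such that the action of $\Aut(B^H)$ on $\Orb_{L'}$ factors through its action on $\Orb_L$. Both actions induce full symmetric groups of degree greater than $6$. The resulting surjection is therefore an isomorphism induced by a bijection. By Proposition~\ref{prop:orbits}(2), the kernel of the action on $\Orb_L$ determines the conjugacy class of $L$. Hence so does the class of $L'$.

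By Proposition~\ref{prop:orbits}(1), the equality $|\Orb_L|=|\Orb_{L'}|$ implies that $n$ and $n'$ are comparable, and that
\[
\Lambda=n\log|A|-n'\log|B|+\log\bigl(w(L')/w(L)\bigr)
\]
is $O(e^{-cn})$ for some $c>0$. If $\Lambda\ne0$, then Theorem~\ref{thm:baker} gives $\log|\Lambda|\ge-C'(\log n)^2$. So $\Lambda=0$ once $r$, and hence $n$, is large.

Finally, suppose that $h\ne1$ lies in every subgroup of finite index in $H$. Then $y(gh)=y(g)$ for every $g\in H$ and every function $y$ on $H$ with finite orbit. In $B^H$, consider the gates $\lambda_U$ with $U=\{b\in\Omega_1\mid b(g)\ne b(gh)\}$, for a fixed site $g$ far from $1$. The set $U$ is non-empty: take a frame at $1$, a symbol $1$ at $g$, and $0$ elsewhere. These gates form a copy of $\Alt(Q)$ which acts trivially on every $\Orb_{L'}$. Its preimage under $\varphi$ is then trivial on $\Orb_L$ for every $r$-deep $L$. This contradicts Lemma~\ref{lem:deep}.
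\end{proof}

\subsection{The size of the alphabet}

Fix an integer $q\ge2$, and let $\varpi$ be its set of prime divisors. For a positive integer $m$, write $m_*$ for the largest divisor of $m$ which is coprime to $q$. We refer to \cite{Aschbacher} for the generalised Fitting subgroup and the orders of the finite simple groups.

\begin{lemma}\label{lem:finite}
There is $C$ such that every finite group $T$ with no non-trivial normal $\varpi$-subgroup satisfies $\log|T|\le C(1+\log|T|_*)^2$.
\end{lemma}
\begin{proof}
We first check, using the classification, that $|S|_*\ge|S|^{1/3}$ for all but finitely many non-abelian finite simple groups $S$. For alternating groups, this holds because the $p$-part of $m!$ is at most $p^m$.

Let $S$ be of Lie type in characteristic $\ell$. The $\ell$-part of $|S|$ lies between $|S|^{1/3}$ and $|S|^{1/2}$, which settles the case $\ell\notin\varpi$. Suppose that $\ell\in\varpi$. By the order formulae, the part of $|S|$ prime to $\ell$ divides a product of $O(\sqrt{\log|S|})$ numbers $\ell^k-1$ with $k=O(\log|S|)$. For $p\in\varpi\setminus\{\ell\}$, the $p$-part of $\ell^k-1$ is $O(k)$. Hence $|S|_*\ge|S|^{1/2-o(1)}$.

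It follows that there is $c\ge1$ with $|S|\le|S|_*^c$ for every non-abelian finite simple group $S$ which is not a $\varpi$-group.

Let $F^*$ be the generalised Fitting subgroup of $T$. The Fitting subgroup has order coprime to $q$, and the quotient of $F^*$ by it is the product of the simple quotients of the components of $T$. None of these is a $\varpi$-group, since the corresponding component would then be a subnormal $\varpi$-subgroup. So $|F^*|\le|T|_*^c$. As $F^*$ contains its centraliser,
\[
|T|\le|F^*|\,|\Aut(F^*)|\le|F^*|^{1+\log_2|F^*|}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:alphabet}]
It remains to show that $|A|=|B|$. Call a subgroup of $G$ or $H$ \emph{deep} if Proposition~\ref{prop:match} applies to it. Writing $v_p$ for the $p$-adic valuation, \eqref{eq:match} gives
\[
n\,v_p(|A|)-n'\,v_p(|B|)=O(\log n)
\]
for every prime $p$. Letting $n\to\infty$ shows that the valuation vectors of $|A|$ and $|B|$ are proportional. So $|A|=q^a$ and $|B|=q^b$ for an integer $q\ge2$. By symmetry, it suffices to rule out $a<b$.

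Assume $a<b$. Let $L$ be a deep normal subgroup of $G$, so that $w(L)=n$. Put $w'=w(L')$ and $j=an-bn'$. Then \eqref{eq:match} reads $n=w'q^j$. If $j\le0$, then $n\le w'\le n'$, so $j\le-n'$ and $2^{n'}\le w'/n\le n'$, which is absurd. Thus $j>0$. Now $w'$ divides both $n$ and $n'$, and hence divides $j$. We obtain
\begin{equation}\label{eq:form}
n=w'q^j,\qquad n_*\le w'\le j\le\log_2n .
\end{equation}

We claim that $|T|_*$ is bounded as $T$ ranges over the finite quotients of $G$. Factoring out the largest normal $\varpi$-subgroup does not change $|T|_*$, so we may assume that Lemma~\ref{lem:finite} applies. Intersect the kernel of $G\to T$ with a fixed deep normal subgroup, of index $m_0$ say. By \eqref{eq:form},
\[
|T|_*\le\log_2(m_0|T|)=O\bigl((1+\log|T|_*)^2\bigr),
\]
and the claim follows.

Let $N$ be a deep normal subgroup of $H$, with partner $N'\le G$. By \eqref{eq:match}, $[H:N]_*=w(N')_*$. This is bounded, because $w(N')$ divides the order of a finite quotient of $G$. Every subgroup of finite index in $H$ contains such an $N$. So $m_*$ is bounded as $m$ ranges over the finite indices of subgroups of $H$.

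Return to $L$ and $L'$. For $p\in\varpi$, \eqref{eq:form} gives $v_p(j)<j\le v_p(an)$. Since $bn'=an-j$, it follows that $v_p(bn')=v_p(j)$. Therefore $bn'\le j\,(bn')_*=O(j)$, and
\[
an=bn'+j=O(\log n).
\]
This is false when $n$ is large.
\end{proof}

\begin{Remark}
If $G$ and $H$ both map onto $\Z$, as they do in Theorem~\ref{thm:families}, then Lemma~\ref{lem:finite} and the classification are not needed. Intersecting a fixed deep normal subgroup with a normal subgroup of large prime index already contradicts \eqref{eq:form}.
\end{Remark}

\subsection{Free groups, surface groups and free abelian groups}

Since $|A|=|B|$, equation \eqref{eq:match} gives $2^{n'-n}\le n'$. Proposition~\ref{prop:match} therefore has the following consequence. There is $r$ such that, for all large $n$,
\begin{equation}\label{eq:growth}
d_G(r,n)\le s_H(n+2\log_2n).
\end{equation}
Here $d_G(r,n)$ counts the conjugacy classes of $r$-deep subgroups of $G$ of index at most $n$, and $s_H(N)$ counts the subgroups of $H$ of index at most $N$.

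\begin{proof}[Proof of Theorem~\ref{thm:families}]
All the listed groups are infinite and residually finite. One implication is immediate. For the other, we know that $|A|=|B|$. By symmetry, it suffices to show that the rank or genus of $G$ is at most that of $H$.

Let $G$ and $H$ be free of ranks $k$ and $l$, with their standard generators, and put $c=|\Ball_r|$. Identify $\Ball_r$ with a subset of $\{1,\dots,n\}$. Right multiplication by each generator of $G$ gives a partial injection of $\Ball_r$ without cycles. Extend the first to a fixed $n$-cycle, and the others to arbitrary permutations. This gives at least $((n-c)!)^{k-1}$ transitive actions with $r$-deep point stabilisers. The centraliser of an $n$-cycle has order $n$, so $d_G(r,n)\ge((n-c)!)^{k-1}/n$. On the other hand, $H$ has at most $(m!)^l/(m-1)!$ subgroups of index $m$. Taking logarithms in \eqref{eq:growth} and dividing by $n\log n$ gives $k\le l$.

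Let $G$ and $H$ be surface groups of genera $g$ and $g'$. There are $(2+o(1))(n!)^{2g-1}$ homomorphisms $G\to\Sym(n)$, and the proportion which are transitive tends to $1$; see Liebeck and Shalev \cite{LS}. By Magee and Puder \cite{MP}, the expected number of fixed points of a given non-trivial element of $G$, under a uniformly random homomorphism, is bounded as $n\to\infty$. Hence, with probability tending to $1$, some point is fixed by no element of $\Ball_r\setminus\{1\}$. It follows that $d_G(r,n)\ge(n!)^{2g-2}$ for large $n$. The group $H$ has $O(m\,(m!)^{2g'-2})$ subgroups of index $m$, so \eqref{eq:growth} gives $g\le g'$.

Finally, let $G=\Z^k$ and $H=\Z^l$. Counting matrices in Hermite normal form shows that $s_{\Z^k}(N)$ lies between two positive multiples of $N^k$. Every subgroup of finite index in $(r+1)\Z^k$ is $r$-deep, so $d_G(r,n)$ is also at least a positive multiple of $n^k$ for large $n$. Now \eqref{eq:growth} gives $k\le l$.
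\end{proof}

We leave two questions unanswered.

\begin{enumerate}[label={\bf Q.\arabic*}]
\item Under the hypotheses of Theorem~\ref{thm:alphabet}, must $G$ and $H$ be isomorphic?
\item Does $\Aut(A^G)$ determine $|A|$ for every infinite finitely generated group $G$?
\end{enumerate}

\end{document}
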